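\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\RP{\mathbb{R}\mathbf{P}}
\def\CP{\mathbb{C}\mathbf{P}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\Sph{\mathbb{S}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\gl}{gl}

\title[Paired Projective Coordinates]{Exponential Dimension Reduction for Paired Projective Coordinates via Stable Euler Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Projective coordinates represent a class in $H^1(B;\Z/2)$ by a map $B\to\RP^k$. The least possible $k$ is the $\Z/2$-index of the associated double cover. We study this dimension for paired data, that is, for products of double covers. The topological Hedetniemi conjecture predicts that it is the smaller of the dimensions of the two factors. We show that it can be exponentially smaller: for every $n$ there are finite free $\Z/2$-complexes $X$ and $Y$ of index at least $n$ such that $X\times Y$ has index $O(\log^3 n)$. The same holds for $\Z/p$ and lens coordinates. It follows that there are graphs of chromatic number at least $n$ whose categorical product has chromatic number $O(\log^2 n)$. The previous upper bounds known to us for this quantity, the Poljak--R\"odl function, are linear in $n$.
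\end{abstract}

\maketitle

\section{Introduction}

Cohomology classes can be used as coordinates for data. Perea \cite{Perea} showed how a persistent class $w\in H^1(B;\Z/2)$, on a neighborhood $B$ of a data set, yields an explicit map from $B$ to a real projective space. Similar constructions now exist for lens spaces \cite{PP} and for general Eilenberg--MacLane spaces \cite{XP}. The map in \cite{Perea} has one homogeneous coordinate per landmark, so it is followed by a reduction step which lowers the target dimension. This raises a basic question: how far can the dimension be lowered, by any method, without changing the class?

The answer is a classical invariant. If $X\to B$ is the double cover determined by $w$, then $w$ is induced by a map $B\to\RP^k$ exactly when there is an equivariant map $X\to S^k$. The least such $k$ is the \emph{index} $\ind X$ \cite{Mat}. It is at most $\dim B$, and Frick, Hosseini, Myzelev, Narnapatti and Vasileuski \cite{FHMNV} recently proved that it is $O(\log^2 v)$ when $B$ is a simplicial complex with $v$ vertices. Lower bounds come from the powers of $w$, and from $K$-theory \cite{PS,Stolz}.

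Much less is known about how the index behaves when data are combined. Suppose that two measurements, with values in $X$ and $Y$, are known up to one common sign. The paired observations then live in $(X\times Y)/(\Z/2)$. Coordinates for either measurement are also coordinates for the pair, so
\begin{equation}\label{eq:min}
\ind(X\times Y)\le \min\{\ind X,\ind Y\}.
\end{equation}
The \emph{topological Hedetniemi conjecture} states that equality always holds. It goes back to Matsushita \cite{Matsushita} and Wrochna \cite{Wrochna}, who derived it from Hedetniemi's conjecture on graph colorings and verified it when the left side is at most $1$. Daneshpajouh, Karasev and Volovikov \cite{DKV} proved it when one factor is a sphere, and proved its analogue for the cohomological index. Bui and Daneshpajouh \cite{BD} showed that the version for a finite group can hold only for cyclic $p$-groups and generalized quaternion groups. We will show that it fails for $\Z/2$, and for all these remaining groups, by an exponential margin.

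This has a consequence for graphs. The Poljak--R\"odl function \cite{PR} is
\[
f(n)=\min\{\chi(G\times H)\,:\,\chi(G),\chi(H)\ge n\},
\]
where $G\times H$ is the categorical product. Hedetniemi's conjecture said that $f(n)=n$, and Shitov \cite{Shitov} disproved it. Tardif and Zhu \cite{TZ} then showed that $n-f(n)$ is unbounded, He and Wigderson \cite{HW} that $f(n)\le(1-\delta)n$ for some $\delta>0$ and large $n$, and Zhu \cite{Zhu} that $f(n)\le(\frac12+o(1))n$. The last is the strongest asymptotic bound that we know of. These results are combinatorial and do not decide the topological conjecture. Our examples give $f(n)=O(\log^2 n)$.

\subsection{Approach}
Low-dimensional coordinates are nowhere-zero sections of a multiple of a line bundle. The Euler class in stable cohomotopy is an obstruction to such a section. We build $X$ so that a small power of the Euler class is divisible by $2^t$, and $Y$ so that a small power is annihilated by $2^t$. On $X\times Y$ the product of these two powers is then zero.

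Two general results make this work. The first shows that a vanishing stable Euler class gives an actual section, in any dimension, at the cost of a logarithmic factor (Theorem \ref{thm:section}). The second lets us impose a relation in stable cohomotopy on a space while preserving its cohomology in a chosen theory (Theorem \ref{thm:kill}). We preserve connective $K$-theory for $X$ and ordinary cohomology for $Y$, and this keeps both indices large. Each result rests on a step which doubles a range of dimensions, and this is the source of the logarithms.

\subsection{Organization}
Subsection \ref{sub:motivation} motivates and states the main theorem. Section \ref{sec:prelim} collects the standard results that we use. Sections \ref{sec:sections} and \ref{sec:kill} prove the two general results. In Section \ref{sec:pair} we construct $X$ and $Y$, and in Section \ref{sec:graphs} we pass to graphs.

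\subsection{Motivation and road map}\label{sub:motivation}
For complex projective coordinates a collapse is easy to arrange. Take complex line bundles over spaces $B_1$ and $B_2$, with first Chern classes of orders $2$ and $3$. High-dimensional lens spaces give examples in which many powers of each class are nonzero, so each bundle needs a large $\CP^k$. Now pass to the space of unitary isomorphisms from a fiber of the first bundle to a fiber of the second. There the two bundles agree. Their Chern class is annihilated by $2$ and by $3$, so they are trivial.

For real coordinates only the prime $2$ is available, and in ordinary cohomology there is no collapse at all \cite{DKV}. We use a different reason for a product to vanish:
\[
(2^t\mu)\cdot\nu=\mu\cdot(2^t\nu)=0\qquad\text{whenever }2^t\nu=0.
\]
Applying this to stable Euler classes leads to the following result (Theorem \ref{thm:main} and Corollary \ref{cor:PR}).

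\medskip
\noindent\textbf{Theorem.} \emph{For every $n$ there are finite free $\Z/2$-complexes $X$ and $Y$ with}
\[
\ind X\ge n,\qquad \ind Y\ge n,\qquad \ind(X\times Y)\le(4+o(1))\log_2^3 n .
\]
\emph{Moreover, the Poljak--R\"odl function satisfies $f(n)=O(\log^2 n)$.}

\medskip
Thus two data sets can each require $\RP^n$, while their pairing has coordinates in a projective space of polylogarithmic dimension.

\section{Preliminaries}\label{sec:prelim}

\subsection*{The Index}
Let $G$ be a finite group. A \emph{free $G$-complex} is a CW complex whose cells are permuted freely by $G$. The index of a finite free $G$-complex $X$ is the least dimension of a free $G$-complex to which $X$ maps equivariantly. Products carry the diagonal action. For $G=\Z/2$ this agrees with the definition above, since $S^k$ is $(k-1)$-connected.

Let $p$ be a prime and let $G=\Z/p$ act on $\C$ by the $p$-th roots of unity. Then $X$ determines a complex line bundle $\ell=X\times_G\C$ over $X/G$. A unit section of the Whitney sum $q\ell$ is an equivariant map $X\to S^{2q-1}$. This sphere is a $(2q-2)$-connected free $G$-complex of dimension $2q-1$, so
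\begin{equation}\label{eq:index}
\ind X\le 2q-1\quad\Longleftrightarrow\quad q\ell\text{ has a nowhere-zero section.}
\end{equation}
In particular, $\ind X\ge 2q$ if the Euler class of $q\ell$ is nonzero in some complex oriented cohomology theory.

\subsection*{Parametrized Spaces and Spectra}
For background see \cite{ABGHR1,MS}. A space or spectrum \emph{over} a CW complex $B$ is a functor from $B$, regarded as an $\infty$-groupoid, to spaces or spectra. Spaces over $B$ are equivalent to fibrations with base $B$. Joins, smash products, cofibers and Postnikov truncations are formed fiberwise, and are understood in the homotopical sense. We write $\Sph$ for the sphere spectrum, regarded as constant over $B$, and $[F,F']_B$ for homotopy classes of maps over $B$.

A spectrum is \emph{$c$-connective} if its homotopy groups vanish below degree $c$. A map of spaces is \emph{$c$-connected} if its homotopy fibers are $(c-1)$-connected. Connectivity of an object over $B$ refers to its fibers. The first two facts below follow by induction on cells, and the third is an adjunction.
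\begin{itemize}
\item[(P1)] Let $\dim B\le D$. A $(D-1)$-connected space over $B$ has a section, and $[\Sph,F]_B=0$ for every $(D+1)$-connective $F$.
\item[(P2)] If $B$ is finite, then $[\Sph,-]_B$ commutes with filtered colimits.
\item[(P3)] Let $E$ be an $E_\infty$-ring spectrum and let $T\to B$ have homotopy fibers $T_b$. Then $E^j(T)$ is the group of homotopy classes of $E$-module maps $E\wedge\Sigma^\infty_+T_b\to\Sigma^jE$ over $B$.
\end{itemize}

\subsection*{Stable Euler Classes}
For a space $A$ over $B$, let $C(A)$ be the cofiber of $\Sigma^\infty_+A\to\Sph$. The map
\[
e(A):\Sph\longrightarrow C(A)
\]
is the \emph{stable Euler class} of $A$ \cite{CJ,KW}. Equivalently, $C(A)$ is the suspension spectrum of the unreduced suspension $SA$, based at one pole, and $e(A)$ is the other pole. For joins one has
\begin{equation}\label{eq:join}
C(A*A')\simeq C(A)\wedge C(A'),\qquad e(A*A')=e(A)\wedge e(A').
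\end{equation}

If $A=S(V)$ is the sphere bundle of a vector bundle $V$, then $C(A)=S^V$ is the fiberwise one-point compactification, and we write $a_V=e(S(V))$. For the line bundle $\ell$ we abbreviate $a_{k\ell}\in[\Sph,S^{k\ell}]_B$ to $a^k$. If $E$ is complex oriented, the Thom isomorphism identifies $[\Sph,E\wedge S^{k\ell}]_B$ with $E^{2k}(B)$. It takes the image of $a^k$ to the $k$-th power of the usual Euler class of $\ell$.

\subsection*{Units of Ring Spectra}
An $E_\infty$-ring spectrum $R$ has a connective spectrum of units $\gl_1R$. The space $BGL_1R=\Omega^\infty\Sigma\gl_1R$ is the space of $R$-modules equivalent to $R$. We use two facts. Both are functorial, and hence apply over $B$.
\begin{itemize}
\item[(U1)] Let $K$ be a connective spectrum, $\Gamma=\Omega^\infty K$, and $R=E\wedge\Sigma^\infty_+\Gamma$ for an $E_\infty$-ring $E$. The adjunction between $\Sigma^\infty_+\Omega^\infty$ and $\gl_1$ gives a map of spectra $K\to\gl_1R$. The induced map $B\Gamma\to BGL_1R$ sends a $\Gamma$-torsor $T$ to the $R$-module $E\wedge\Sigma^\infty_+T$ \cite{ABGHR1,ABGHR2}.
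\item[(U2)] For $d\ge2$ there is an equivalence of spectra
\[
\tau_{[d,2d-1]}\gl_1R\simeq\tau_{[d,2d-1]}R,
\]
natural in $R$ \cite[Section 5]{MSt}. Here $\tau_{[d,2d-1]}$ retains the homotopy groups in the indicated degrees.
\end{itemize}
The reason for (U2) is that both sides have the same underlying pointed space, and $\Omega^\infty$ is fully faithful on spectra with homotopy in this range.

\section{Coordinates from Vanishing Euler Classes}\label{sec:sections}

It is classical that the stable Euler class is a complete obstruction to a section, provided that the dimension of the base is less than about twice the connectivity of the fiber \cite{CJ,KW}. Our bases have much larger dimension. We therefore restate the classical argument in a form that can be iterated.

\begin{lemma}\label{lem:double}
Let $A$ be a $c$-connected space over $B$, with $c\ge0$ and $e(A)=0$. Then there are a $2c$-connected space $A'$ over $B$ and a map $A'\to A$ over $B$.
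\end{lemma}

\begin{proof}
Let $P_b$ be the space of paths between the two poles in $\Omega^\infty\Sigma^\infty SA_b$. Sending a point to its meridian defines a map $A\to P$ over $B$, which factors through the space of paths between the poles in $SA_b$.

By the Blakers--Massey theorem, the first map in this factorization is $(2c+1)$-connected. Since $SA_b$ is $(c+1)$-connected, the second map is $(2c+2)$-connected by the Freudenthal theorem. Hence $A\to P$ has $2c$-connected homotopy fibers.

A null-homotopy of $e(A)$ is a section of $P$. Let $A'$ be the homotopy pullback of $A\to P$ along this section.
\end{proof}

A join with the sphere bundle of $V$ has zero Euler class as soon as $a_V=0$. So we can apply the lemma again after each such join.

\begin{theorem}\label{thm:section}
Let $V$ be a real vector bundle of rank at least $2$ over a CW complex $B$ of dimension at most $D$, and suppose that $a_V=0$. If $q\ge1$ and $2^{q+1}\ge D+3$, then $qV$ has a nowhere-zero section.
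\end{theorem}

\begin{proof}
We construct $(2^{i+1}-4)$-connected spaces $A_i$ over $B$, with maps $A_i\to S(iV)$. Start with $A_0=\emptyset$, which is $(-2)$-connected.

Given $A_i$, form the join $A_i*S(V)$. It maps to $S(iV)*S(V)=S((i+1)V)$. Since $S(V)$ is connected, the join is $(2^{i+1}-2)$-connected. By \eqref{eq:join} its Euler class is $e(A_i)\wedge a_V=0$. Lemma \ref{lem:double} gives a $(2^{i+2}-4)$-connected space $A_{i+1}$ mapping to it.

Finally, $A_q$ is $(D-1)$-connected, so it has a section by (P1). The image of this section is a section of $S(qV)$.
\end{proof}

\section{Killing Stable Classes while Preserving Cohomology}\label{sec:kill}

Throughout this section $E$ is a connective $E_\infty$-ring spectrum, and $B$ is a finite CW complex of dimension at most $D$.

\begin{definition}
A map $\varphi:F'\to F$ of spectra over $B$ is \emph{$E$-null} if its composite with the unit map $F\to E\wedge F$ is null-homotopic over $B$.
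\end{definition}

Any map $\psi$ from $F$ to an $E$-module over $B$ factors through $E\wedge F$. Therefore
\begin{equation}\label{eq:null}
\psi\circ\varphi=0\quad\text{if $\varphi$ is $E$-null and the target of $\psi$ is an $E$-module.}
\end{equation}
Consider a sequence of $E$-null maps over $B$,
\begin{equation}\label{eq:chain}
\Sph=F_0\xrightarrow{\ \varphi_1\ }F_1\xrightarrow{\ \varphi_2\ }\cdots\xrightarrow{\ \varphi_t\ }F_t ,
\end{equation}
in which $F_t$ is $3$-connective. Let $e=\varphi_t\circ\cdots\circ\varphi_1$. We will make $e$ vanish by passing to a space over $B$, without killing any $E$-cohomology class of $B$.

\subsection*{The Space of Null-Homotopies}
For $b\in B$, let $T_b$ be the space of paths from $e_b$ to $0$ in $\Omega^\infty F_{t,b}$. These spaces are the fibers of a map $T\to B$, and the pullback of $e$ to $T$ is null by construction. Each $T_b$ is a torsor under $\Gamma_b=\Omega^\infty\Sigma^{-1}F_{t,b}$. Put
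\[
R_b=E\wedge\Sigma^\infty_+\Gamma_b,\qquad M_b=E\wedge\Sigma^\infty_+T_b .
\]
Then $R$ is an $E_\infty$-$E$-algebra over $B$, and $M$ is an $R$-module whose fibers are free of rank one. Collapsing $T_b$ to a point gives a map $\varepsilon:M\to E$. It is $R$-linear, where $R$ acts on $E$ through its augmentation.

\begin{lemma}\label{lem:trivial}
If $D\le2^{t+1}$, then $M\simeq R$ as $R$-modules over $B$.
\end{lemma}

\begin{proof}
Write $\mathfrak g=\gl_1R$. By (U1) there is a map $\theta:F_t\to\Sigma\mathfrak g$ over $B$ such that $\theta\circ e$ classifies $M$. It suffices to show that $\theta\circ e=0$.

We claim that for $0\le j\le t$ the composite $F_{t-j}\to F_t\to\Sigma\mathfrak g$ lifts to a map
\[
\theta_j:F_{t-j}\longrightarrow\Sigma\tau_{\ge2^{j+1}}\mathfrak g .
\]
For $j=0$ this holds because $F_t$ is $3$-connective. Suppose that $\theta_j$ is given with $j<t$, and put $d=2^{j+1}$. By (U2) there is a cofiber sequence over $B$
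\[
\Sigma\tau_{\ge2d}\,\mathfrak g\longrightarrow\Sigma\tau_{\ge d}\,\mathfrak g\longrightarrow\Sigma\tau_{[d,2d-1]}R .
\]
Since $E$ is connective, truncations of $E$-modules are $E$-modules, functorially. So the last term is an $E$-module over $B$. By \eqref{eq:null}, the map $\theta_j\circ\varphi_{t-j}$ becomes null in that term. It therefore lifts to the first term, which gives $\theta_{j+1}$.

The target of $\theta_t:\Sph\to\Sigma\tau_{\ge2^{t+1}}\mathfrak g$ is $(2^{t+1}+1)$-connective. Hence $\theta_t=0$ by (P1), and so $\theta\circ e=0$.
\end{proof}

\subsection*{Passing to a Finite Complex}
Assume that $D\le 2^{t+1}$. Let $u\in[\Sph,M]_B$ be the image of $1$ under an equivalence $R\simeq M$. On each fiber, $u_b$ generates $\pi_0M_b$ over $\pi_0R_b$. Since $T_b$ is nonempty, $\varepsilon$ is surjective on $\pi_0$. So $\varepsilon(u_b)$ generates $\pi_0E$ and is a unit. It follows that $\varepsilon u\in E^0(B)$ is a unit.

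Choose a CW model for $T$. For a subcomplex $B'$ let $M'$ be the spectrum over $B$ with fibers $E\wedge\Sigma^\infty_+B'_b$, where $B'_b$ is the homotopy fiber of $B'\to B$.

If $B'$ is the $D$-skeleton of $T$, then $B'_b\to T_b$ is $D$-connected. The cofiber of $M'\to M$ is then $(D+1)$-connective, so $u$ lifts to a class $u'\in[\Sph,M']_B$ by (P1). By (P2), such a lift already exists for a finite subcomplex $B'$ of the $D$-skeleton. Fix this subcomplex, with its map $\pi:B'\to B$ and its collapse map $\varepsilon':M'\to E$.

Under (P3), the pullback of a class $y\in E^*(B)$ is $\pi^*y=y\circ\varepsilon'$. If $\pi^*y=0$, then
\[
y\cdot(\varepsilon u)=y\circ\varepsilon'\circ u'=0,
\]
and hence $y=0$. We have proved the following.

\begin{theorem}\label{thm:kill}
Let $E$ be a connective $E_\infty$-ring spectrum, and let $B$ be a finite CW complex of dimension at most $D\le2^{t+1}$. Let $e$ be the composite of a sequence \eqref{eq:chain} of $t$ $E$-null maps over $B$, with $F_t$ $3$-connective. Then there are a finite CW complex $B'$ of dimension at most $D$ and a map $\pi:B'\to B$ such that $\pi^*e=0$ and
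\[
\pi^*:E^*(B)\longrightarrow E^*(B')
\]
is injective.
\end{theorem}

\section{Two Spaces whose Pairing Has Small Index}\label{sec:pair}

Fix a prime $p$ and an integer $N\ge1$, and put
\[
t=\lceil\log_2(2pN+1)\rceil\ge3,\qquad k=pt+1 .
\]
The case of projective coordinates is $p=2$. Odd primes correspond to the lens coordinates of \cite{PP}.

\subsection*{A Torsion Euler Class}
Our first space is a modification of a sphere.

\begin{proposition}\label{prop:Y}
There is a finite free $\Z/p$-complex $Y$ of dimension at most $2N+1$ such that $\ind Y\ge2N$ and $p^ta^2=0$ over $Y/(\Z/p)$.
\end{proposition}

\begin{proof}
Let $B=S^{2N+1}/(\Z/p)$, with its line bundle $\ell$. Then $c_1(\ell)^N\ne0$ in $H^{2N}(B;\F_p)$. Take $E=H\F_p$ and the sequence of $t$ maps
\[
\Sph\xrightarrow{\ pa^2\ }S^{2\ell}\xrightarrow{\ p\ }S^{2\ell}\xrightarrow{\ p\ }\cdots\xrightarrow{\ p\ }S^{2\ell}.
\]
Each map is $E$-null because $p=0$ in $\pi_0E$, and $S^{2\ell}$ is $4$-connective. Theorem \ref{thm:kill} gives $B'\to B$ such that $p^ta^2=0$ over $B'$, while $c_1(\ell)^N$ remains nonzero. Let $Y$ be the pullback to $B'$ of the cover $S^{2N+1}\to B$. Then $\ind Y\ge2N$ by \eqref{eq:index}.
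\end{proof}

\begin{remark}
The exponent $t$ cannot be much smaller. Let $p=2$ and suppose that $2^ra^2=0$. In $K$-theory this gives $2^r(1-\ell)^2=2^{r+1}(1-\ell)=0$. So $2^{r+1}\ell$ is stably trivial, and its top Stiefel--Whitney class $w^{2^{r+2}}$ vanishes. If $w^{2N}\neq0$, this forces $2^{r+2}>2N$.
\end{remark}

\subsection*{A Divisible Euler Class}
Our second space is a modification of a lens space. Let
\[
L=S^{2pN+1}/(\Z/p^2),
\]
and let $\lambda$ be its standard complex line bundle. The quotient of the sphere by the subgroup of order $p$ is a $\Z/p$-cover of $L$, whose line bundle is $\ell=\lambda^{\otimes p}$. For $p=2$ this cover is the odd-dimensional projective space with the involution studied in \cite{PS,Stolz}. The nonvanishing statement in the next lemma is the familiar $K$-theoretic lower bound for its index.

Let $ku$ be connective complex $K$-theory, with Bott class $\beta$. Let $u,x\in ku^2(L)$ be the Euler classes of $\lambda$ and $\ell$.

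\begin{lemma}\label{lem:ku}
In $ku^*(L)$ the class $x^k$ is divisible by $p^t$, and $x^N\neq0$.
\end{lemma}

\begin{proof}
Put $z=1-\beta u\in ku^0(L)$ and $\Phi(z)=1+z+\cdots+z^{p-1}$. The formal group law of $ku$ is multiplicative, so the Euler class of $\lambda^{\otimes j}$ is $u(1+z+\cdots+z^{j-1})$. Taking $j=p$ and $j=p^2$, and using that $\lambda^{\otimes p^2}$ is trivial, we get
\[
x=u\,\Phi(z),\qquad x\,\Phi(z^p)=0 .
\]
There is an integer polynomial $g$ with $\Phi(z)^p=\Phi(z^p)+p\,g(z)$. Hence
\[
x^{p+1}=x\,u^p\,\Phi(z)^p=p\,u^pg(z)\,x .
\]
Applying this $t$ times gives $x^{pt+1}=p^t\,(u^pg(z))^t\,x$, which is the first claim.

For the second claim we pass to periodic $K$-theory, where \cite[Section 2.7]{Atiyah}
\[
K^0(L)=\Z[z]\big/\big(z^{p^2}-1,\ (1-z)^{pN+1}\big).
\]
Send $z$ to a primitive $p^2$-th root of unity $\zeta$. This defines a ring homomorphism to $\Z[\zeta]/(1-\zeta)^{pN+1}$, which takes $\beta^Nx^N=(1-z^p)^N$ to $(1-\zeta^p)^N$. The element $1-\zeta^p$ has valuation $p$ at the prime $(1-\zeta)$. So its $N$-th power has valuation $pN$ and is nonzero in the quotient.
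\end{proof}

We now promote this divisibility from $ku$ to stable cohomotopy.

\begin{proposition}\label{prop:X}
There is a finite free $\Z/p$-complex $X$ of dimension at most $2pN+1$ such that $\ind X\ge2N$ and $a^{tk}=p^t\mu$ for some class $\mu$ over $X/(\Z/p)$.
\end{proposition}

\begin{proof}
Let $\iota:\Sph\to\Sph/p^t$ be the cofiber of multiplication by $p^t$. Since $t\ge2$, the identity map of $\Sph/p^t$ is annihilated by $p^t$ \cite{AT}. Over $L$ define
\[
F_i=S^{ik\ell}\wedge\Sph/p^t\quad(1\le i\le t),\qquad \varphi_1=a^k\wedge\iota,\qquad \varphi_i=a^k\wedge1_{F_{i-1}}\quad(i\ge2).
\]
Note that $\varphi_1=(a^k\wedge 1_{\Sph/p^t})\circ\iota$.

By Lemma \ref{lem:ku} and the Thom isomorphism, the image of $a^k$ in $[\Sph,ku\wedge S^{k\ell}]_L$ equals $p^t\xi$ for some $\xi$. Let $F$ be $\Sph/p^t$ or one of the $F_i$. The composite of $a^k\wedge1_F$ with the unit map of $ku$ is then
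\[
(p^t\xi)\wedge1_F=\xi\wedge(p^t\,1_F)=0 .
\]
So every $\varphi_i$ is $ku$-null. Moreover $F_t$ is $3$-connective, and $\dim L\le2^t$.

Theorem \ref{thm:kill} gives $B'\to L$ such that $a^{tk}\wedge\iota=0$ over $B'$, while $x^N$ remains nonzero. By the cofiber sequence
\[
S^{tk\ell}\xrightarrow{\ p^t\ }S^{tk\ell}\longrightarrow S^{tk\ell}\wedge\Sph/p^t,
\]
the class $a^{tk}$ is divisible by $p^t$ over $B'$. Let $X$ be the pullback to $B'$ of the $\Z/p$-cover of $L$. Then $\ind X\ge2N$ by \eqref{eq:index}.
\end{proof}

\subsection*{The Pairing}
We can now combine the two constructions.

\begin{theorem}\label{thm:main}
Let $p$ be a prime, let $N\ge1$, and put $t=\lceil\log_2(2pN+1)\rceil$. There are finite free $\Z/p$-complexes $X$ and $Y$ such that
\[
\ind X\ge2N,\qquad\ind Y\ge2N,\qquad\ind(X\times Y)<2(t+1)(pt^2+t+2).
\]
\end{theorem}

\begin{proof}
Take $X$ and $Y$ from Propositions \ref{prop:X} and \ref{prop:Y}, and let $P=(X\times Y)/(\Z/p)$. Both projections of $X\times Y$ are equivariant. Hence the line bundle $\ell$ over $P$ is the pullback of the line bundle over $X/(\Z/p)$, and also of the one over $Y/(\Z/p)$. Both relations therefore hold over $P$. With $s=tk+2=pt^2+t+2$ we obtain
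\[
a^s=a^{tk}\wedge a^2=(p^t\mu)\wedge a^2=\mu\wedge(p^ta^2)=0 .
\]
The dimension of $P$ is at most $(2pN+1)+(2N+1)\le2^{t+1}$. So Theorem \ref{thm:section} applies with $V=s\ell$ and $q=t+1$, and $(t+1)s\ell$ has a nowhere-zero section. By \eqref{eq:index} we conclude that $\ind(X\times Y)\le2(t+1)s-1$.
\end{proof}

Taking $p=2$ and $N=\lceil n/2\rceil$ gives the bound $(4+o(1))\log_2^3n$ of the introduction.

\medskip
\noindent\underline{Example:} Let $p=2$ and $N=16383$, so that $t=16$. Neither $X$ nor $Y$ has coordinates in $\RP^{32765}$, but their pairing has coordinates in $\RP^{18019}$.

\medskip
The theorem also limits the certificates one can use to choose a target dimension. Suppose that an invariant $h$ satisfies $h\le\ind$ and $h(X\times Y)\ge\min\{h(X),h(Y)\}$, as the cohomological index does. Then $h=O(\log^3n)$ on one of our two spaces, although both have index at least $n$.

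\begin{corollary}\label{cor:groups}
Let $G$ be a nontrivial cyclic $p$-group or a generalized quaternion $2$-group. For every $n\geq 2$ there are finite free $G$-complexes of index at least $n$ whose product has index $O_G(\log^3n)$.
\end{corollary}

\begin{proof}
The group $G$ has a unique subgroup $H$ of prime order, and $H$ is central. Put $m=[G:H]$. For a finite free $H$-complex $Z$, let $Z^\sharp\cong Z^m$ be the $G$-complex of $H$-maps $G\to Z$. The subgroup $H$ acts diagonally on $Z^m$, hence freely on cells. Every nontrivial subgroup of $G$ contains $H$, so $G$ acts freely on cells as well.

The diagonal $Z\to Z^\sharp$ is $H$-equivariant, so $\ind Z^\sharp\ge\ind Z$. An $H$-map from $Z$ to a free complex of dimension $j$ induces a $G$-map from $Z^\sharp$ to a free complex of dimension $mj$, so $\ind Z^\sharp\le m\ind Z$. Since $X^\sharp\times Y^\sharp=(X\times Y)^\sharp$, the result follows from Theorem \ref{thm:main}.
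\end{proof}

Together with \cite{BD}, this shows that equality in \eqref{eq:min} fails for every nontrivial finite group.

\section{Colorings of Products of Graphs}\label{sec:graphs}

In the categorical product $G\times H$, the vertices $(u,v)$ and $(u',v')$ are adjacent when $uu'$ is an edge of $G$ and $vv'$ is an edge of $H$. The next two lemmas are known. We include short proofs to keep the deduction self-contained.

\subsection*{From Spaces to Graphs}
The first is the link between the two conjectures found in \cite{Matsushita,Wrochna}.

\begin{lemma}\label{lem:borsuk}
Let $X$ and $Y$ be finite free $\Z/2$-complexes. There are finite graphs $G$ and $H$ with
\[
\chi(G)\ge\ind X+2,\qquad\chi(H)\ge\ind Y+2,\qquad\chi(G\times H)\le\ind(X\times Y)+2 .
\]
\end{lemma}

\begin{proof}
Write the involutions as $x\mapsto-x$, and choose invariant metrics $\mathbf d$. For $\delta>0$ choose finitely many points of $X$ whose open $\delta$-balls cover $X$. Let $G$ have these points as vertices, with $u$ adjacent to $u'$ when $\mathbf d(u,-u')<2\delta$. Define $H$ from $Y$ in the same way. For small $\delta$ neither graph has loops.

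Suppose that $G$ is properly colored with $c$ colors. Let $U_i$ be the union of the $\delta$-balls around the vertices of color $i$. No $U_i$ contains both $x$ and $-x$, since otherwise two vertices of color $i$ would be adjacent. If $\{\rho_i\}$ is a partition of unity subordinate to $\{U_i\}$, then
\[
x\longmapsto\big(\rho_i(x)-\rho_i(-x)\big)_{i=1}^c
\]
is odd and nowhere zero, and its coordinates sum to zero. Hence $\ind X\le c-2$. The same argument applies to $H$.

Now let $g:X\times Y\to S^j$ be equivariant. Cover $S^j$ by the radial projections $A_1,\dots,A_{j+2}$ of the facets of a regular simplex centered at the origin. Each $A_i$ is at positive distance from $-A_i$. Color the vertex $(u,v)$ by some $i$ with $g(u,v)\in A_i$. If $(u',v')$ is adjacent to $(u,v)$, then $g(u',v')$ is close to $-g(u,v)$ by uniform continuity. For small $\delta$ the coloring is therefore proper.
\end{proof}

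With Theorem \ref{thm:main} this already gives $f(n)=O(\log^3n)$.

\subsection*{Arc Graphs}
One logarithm can be removed with the arc graphs of Poljak and R\"odl \cite{PR}. The vertices of $\partial G$ are the ordered pairs $(u,u')$ of adjacent vertices of $G$, and $(u,u')$ is joined to every $(u',u'')$.

\begin{lemma}\label{lem:arc}
We have $\chi(\partial G)\ge\log_2\chi(G)$. If $\chi(G\times H)\le2^b$, then $\chi(\partial G\times\partial H)\le4b^2$.
\end{lemma}

\begin{proof}
Given a proper coloring of $\partial G$, assign to $u$ the set of colors of the pairs that start at $u$. For an edge $uu'$, the color of $(u,u')$ belongs to the set of $u$ and not to the set of $u'$. This proves the first claim.

Let $c$ be a proper coloring of $G\times H$ by binary strings of length $b$. For distinct strings $\alpha,\alpha'$ put $\Delta(\alpha,\alpha')=(i,\alpha_i)$, where $i$ is the first position at which they differ. This takes at most $2b$ values, and $\Delta(\alpha,\alpha')\ne\Delta(\alpha',\alpha'')$ whenever both sides are defined. Give the vertex $((u,u'),(v,v'))$ the color
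\[
\Big(\Delta\big(c(u,v),c(u',v')\big),\ \Delta\big(c(u,v'),c(u',v)\big)\Big).
\]
Consider an edge of $\partial G\times\partial H$. Order its ends so that their first coordinates are $(u,u')$ and $(u',u'')$. If their second coordinates are $(v,v')$ and $(v',v'')$, then the first entries of the two colors differ. Otherwise their second coordinates are $(v,v')$ and $(v'',v)$, and the second entries differ.
\end{proof}

\begin{corollary}\label{cor:PR}
The Poljak--R\"odl function satisfies $f(n)=O(\log^2n)$.
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main} and Lemma \ref{lem:borsuk}, there are graphs $G$ and $H$ with $\chi(G),\chi(H)\ge2^n$ and $\chi(G\times H)=O(n^3)$. Apply Lemma \ref{lem:arc} with $b=3\log_2n+O(1)$.
\end{proof}

\section{Discussion}

We have shown that the least target dimension of projective coordinates can drop exponentially when two data sets are paired. The two spaces owe their large indices to different cohomology theories, ordinary cohomology for one and $K$-theory for the other, and neither obstruction survives on the product. The examples are existence results: we control their dimension, but we do not estimate their number of cells or give explicit formulas for the coordinates.

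Several questions remain open. We do not know whether the exponent $3$ can be lowered, nor whether $\ind(X\times Y)$ must tend to infinity with $\min\{\ind X,\ind Y\}$. The corresponding question for graphs, whether $f$ is unbounded, is the weak Hedetniemi conjecture, and our bound does not settle it. The losses in Theorems \ref{thm:section} and \ref{thm:kill} grow with the dimension of the base, so a bounded example would require a further idea.

\end{document}
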